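# Ray tracing through the electron cyclotron resonance, derived from the linearized Vlasov–Maxwell system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study short electromagnetic waves in a three-dimensional inhomogeneous magnetized plasma, governed by the self-consistent linearized relativistic Vlasov–Maxwell system. The wavelength and the temperature tend to zero at the same rate, so that the first two cyclotron harmonics have optical depth of order one. We prove that wave energy follows the rays of the cold plasma. At each transversal crossing of these resonances, at any angle to the magnetic field, it is multiplied by an explicit factor $e^{-\tau}$, and the lost energy is deposited at the crossing point. The result requires a geometric no-echo condition. We show that without this condition ray tracing can be wrong at leading order.

## 1. Introduction and results

### 1.1 The problem and previous work

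Electron cyclotron heating is computed by a standard recipe [3, 15]. One follows the rays of the cold plasma and attenuates the power in each resonance layer, using the dielectric tensor of a uniform hot plasma. The usual derivation assumes that the anti-Hermitian part of this tensor is small.

Lafitte and Maj [14] point out that this assumption "is always violated near cyclotron resonances", that the standard methods are "justified by heuristic arguments only", and that "a satisfactory theory is not available". See also [18]. This paper gives such a theory for the first two harmonics.

The closest rigorous results known to me are the following.

- **Uniform plasmas.** Lafitte and Maj [14] construct the relativistic conductivity operator for a prescribed wave field. Bedrossian and Wang [2] treat the self-consistent electrostatic problem in a constant magnetic field. Han-Kwan, Nguyen and Rousset [12] treat linearized Vlasov–Maxwell without a background field.
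- **Inhomogeneous plasmas.** Cheverry and Fontaine [4] derive local dispersion relations in variable magnetic fields. Resonant absorption is understood for the hybrid resonance of the cold fluid model [7, 13]. For kinetic damping around one-dimensional electrostatic equilibria, see [17] and its references.
- **Semiclassical analysis.** Energy transport is known for separated modes [11], and Landau–Zener formulas are known for finite systems [5, 8, 9]. At a cyclotron resonance the wave crosses an eigenvalue of infinite multiplicity, with an unbounded coupling.

To my knowledge, no earlier theorem derives transmission through a cyclotron resonance layer from the kinetic equations.

### 1.2 The model

Let $h\to0$ be the ratio of the reduced wavelength to the size of the plasma. The speed of light is $1$, the electron charge and mass are absorbed into the fields, and the ions are immobile. With $\gamma=(1+|p|^2)^{1/2}$ and $v=p/\gamma$, the system on $\mathbb R^3_x\times\mathbb R^3_p$ is

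$$
\begin{aligned}
&h\partial_tf+hv\cdot\nabla_xf+(E_0+v\times B_0)\cdot\nabla_pf=-E\cdot\nabla_pF_0,\\
&h\partial_tE=h\nabla\times B-\int vf\,dp,\qquad h\partial_tB=-h\nabla\times E .
\end{aligned}\tag{1}
$$

The background is the Maxwell–Jüttner distribution with density $n(x)$ and temperature $hT(x)$:

$$F_0=n\,e^{-\gamma/(hT)}\Big/\int e^{-\gamma/(hT)}dp .$$

It is isotropic, so the term $(v\times B)\cdot\nabla_pF_0$ vanishes.

We write $B_0=\Omega R_3$, where $R(x)\in SO(3)$ has columns $R_1,R_2,R_3$, and $E_0=h^2\tilde E$. We assume that $n,T,\Omega,R,\tilde E$ are smooth and bounded with all derivatives, and that $n,T,\Omega$ have positive lower bounds. No symmetry is assumed.

If $T$ is constant and $\tilde E=T\nabla\log n$, the background is an exact equilibrium for arbitrary $n$ and divergence-free $B_0$, with suitable ion density and external currents. The scaling is realistic: a 140 GHz wave in a 1 keV plasma of size 1 m has $h\approx3\cdot10^{-4}$ and $T\approx6$.

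The initial data are

$$(E,B)(0)=(E^{\rm in},B^{\rm in}),\qquad f(0)=\Big(\frac{J^{\rm in}\cdot v}{\sqrt n\,hT}+r^{\rm in}\Big)F_0,$$

where $E^{\rm in},B^{\rm in},J^{\rm in},r^{\rm in}$ are arbitrary $h$-dependent families bounded in $L^2(\mathbb R^3)$. The term $r^{\rm in}$ allows Gauss's law to be imposed; the divergence constraints propagate and are not used below. For fixed $h$, (1) is well posed for $E,B,\gamma^2f\in L^2$, being a bounded perturbation of the Maxwell and transport groups.

We define the wave field $W$ and the deposited energy density $\mathcal D$ by

$$W=(E,B,J),\quad J=n^{-1/2}\!\int vf\,dp,\qquad \mathcal D=\int_{|p|\le h^{1/3}}\frac{hT|f|^2}{F_0}\,dp-|J|^2 .$$

Thus $\mathcal D$ is the free energy of the particles minus that of their mean motion. Thermal momenta have size $h^{1/2}$, so the cutoff removes only the far tail.

### 1.3 Rays, optical depths and echoes

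The cold plasma is described by the Hermitian $9\times9$ matrix

$$H_c(x,k)(E,B,J)=\big(-k\times B-i\sqrt n\,J,\ \ k\times E,\ \ i\sqrt n\,E+iJ\times B_0\big).$$

Let $\mathcal M$ be the set of $z=(x,k,\omega)$ such that $\omega\neq0$ is a simple eigenvalue of $H_c(x,k)$. Locally $\omega=\lambda(x,k)$, with a smooth unit eigenvector $e=(\mathsf E,\mathsf B,\mathsf J)$. *Rays* solve $\dot x=\nabla_k\lambda$, $\dot k=-\nabla_x\lambda$.

For a vector $a$, put $a_\parallel=a\cdot R_3$ and $a_\pm=a\cdot(R_1\pm iR_2)/\sqrt2$. A *crossing* is a point of a ray where $\omega=m\Omega(x)$ with $|m|\in\{1,2\}$. Its *optical depth* is

$$
\tau=\frac{2\pi T\,|k_\pm\mathsf J_\parallel+k_\parallel\mathsf J_\pm|^2}{|\dot x\cdot\nabla\Omega|}\quad(m=\pm1),\qquad
\tau=\frac{2\pi T\,|k_\pm\mathsf J_\pm|^2}{|\dot x\cdot\nabla\Omega|}\quad(m=\pm2).\tag{2}
$$

A crossing $(t_*,x_*,k_*)$ has an *echo* at time $t_*+r$, with $r>0$, if the vector $k(r)=k_*-rm\nabla\Omega(x_*)$ satisfies both

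$$k(r)_\parallel=-k_{*\parallel}\qquad\text{and}\qquad\det\big(H_c(x_*,k(r))-\omega\big)=0 .\tag{3}$$

Unless $k_*$ and $\nabla\Omega$ are both orthogonal to $B_0$, the first equation has at most one solution $r$. An echo then requires the second equation to hold at that same $r$.

Fix $t_f>0$. A point $z\in\mathcal M$ is *regular* if the following hold on $[0,t_f]$.

1. Its ray stays in $\mathcal M$ and does not start at a crossing.
2. We have $\dot x\cdot\nabla\Omega\ne0$ whenever $\omega=m\Omega$ with $|m|\le3$.
3. No echo occurs.

Regular points form an open set. Indeed, condition 2 excludes echoes with small $r$ locally uniformly, and the rest follows by compactness.

### 1.4 Main results

Write $a^w$ for the Weyl quantization with $k\leftrightarrow hD_x$ and $\omega\leftrightarrow ih\partial_t$, where $D=-i\partial$. After extraction of a subsequence, the data have a Wigner measure $\mu_0$ on $\mathcal M$. It is defined on each branch by

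$$\langle(a\,ee^*)^wW(0),W(0)\rangle\to\int a\,d\mu_0 .$$

For regular $z$, let $z(t)=(x(t),k(t),\omega)$ be its ray, with crossing times $t_j$ and optical depths $\tau_j$. Put

$$\mathcal A(t,z)=\exp\Big(-\sum_{t_j<t}\tau_j\Big).$$

**Theorem 1 (ray tracing is valid).** *Suppose that $\|W(0)\|^2\to\mathcal E$ and that $\mu_0$ gives mass $\mathcal E$ to the regular points. Then, for every smooth matrix symbol $a(t,x,k,\omega)$ compactly supported in $\{0<t<t_f\}$,*

$$\langle a^wW,W\rangle_{L^2_{t,x}}\to\int_0^{t_f}\!\!\int\mathcal A(t,z)\,(e^*ae)(t,z(t))\,d\mu_0(z)\,dt .$$

*Moreover, weakly as measures on $(0,t_f)\times\mathbb R^3$,*

$$|W|^2\rightharpoonup\int\mathcal A(t,z)\,\delta_{x(t)}\,d\mu_0(z),\qquad
\mathcal D\rightharpoonup\int\sum_{t_j<t}\mathcal A(t_j,z)(1-e^{-\tau_j})\,\delta_{x(t_j)}\,d\mu_0(z).$$

The data need not have WKB form. Caustics, repeated crossings and arbitrarily large finite optical depths are allowed. So is $k_\parallel=0$, where the absorbing layer is only $O(1)$ wavelengths thick.

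**Theorem 2 (the no-echo condition cannot be dropped).** *Let $n,T$ be constant, $E_0=0$, $R=\mathrm{Id}$, and $\Omega=\Omega(x_1)$ with $\Omega'>0$. Let $\kappa>0$ and $\omega=(n+\kappa^2)^{1/2}$, and suppose $\Omega(0)=\omega$ and $\Omega>\omega/2$. Take $r^{\rm in}=0$ and*

$$(E^{\rm in},B^{\rm in},J^{\rm in})=\Psi(x)e^{i\kappa x_1/h}e_O ,$$

*where $e_O$ is the unit eigenvector of frequency $\omega$ with $\mathsf E\parallel B_0$. Assume that $\Psi\in C_c^\infty(\{x_1<0\})$ is supported in a slab of $x_1$-width less than $2\kappa^2/(\omega\Omega'(0))$.*

*Then, after a fixed finite time, every Wigner measure of $W$ carries energy at least*

$$(1-CT)(1-e^{-\tau})^2\|\Psi\|^2,\qquad\tau=\frac{\pi nT\kappa}{2\omega\Omega'(0)},$$

*on the reflected wave vector $k=(-\kappa,0,0)$. The constant $C$ is independent of $T$.*

Ray tracing predicts no reflection in this example.

**Scope and credit.** The theorems concern the linearized system and give no rate of convergence. They exclude tangential crossings and degeneracies of $H_c$.

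Optical depths have long been computed formally [3], and the value of $\tau$ in Theorem 2 is the classical one for the ordinary wave. Reflection at normal incidence is also known formally [1]. The picture of gyroresonance as conversion into a continuum of ballistic waves, which can convert back, comes from plasma physics; see [16, Ch. 7]. The model in Section 4 is that of Demkov and Osherov [6], and the layer measure in Section 5 is in the spirit of [8]. What is new is the rigorous derivation from (1), in general geometry and for general data.

**Conventions.** We put $\varepsilon=\sqrt h$, $\ell=\log(1/h)$ and $\zeta=(t,x,k,\omega)$. The notation $\tilde O(r)$ means $O(r\ell^N)$ for some $N$. Inner products are linear in the first argument, and $\{a,b\}=\nabla_ka\cdot\nabla_xb-\nabla_xa\cdot\nabla_kb$. We use the standard semiclassical calculus [19], and Wigner measures of Hilbert-space-valued families tested against compact operators [10, 11].

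## 2. Reduction to a symmetric system

Put $p=\varepsilon\Lambda w$ with $\Lambda=\sqrt T R$, and write $F_0\,dp=nM_h\,dw$. Then

$$\gamma=(1+hT|w|^2)^{1/2},\qquad M_h\propto e^{-|w|^2/(1+\gamma)} .$$

Hence $\gamma^{-1}\sqrt{M_h}$ is a smooth function of $hT\in[0,1]$ with values in Schwartz space. At $hT=0$ it equals $\sqrt M$, where $M$ is the standard Gaussian.

Let $\mathcal H=\mathbb C^3\times\mathbb C^3\times L^2(\mathbb R^3_w)$, and let $\mathcal S\subset\mathcal H$ consist of the vectors whose last component is Schwartz. Operators in $w$ act as zero on the first two components unless stated otherwise. With $L=i(w_1\partial_{w_2}-w_2\partial_{w_1})$, define

$$H_0(E,B,g)=\Big(-k\times B-i\sqrt nR\!\int w\sqrt Mg\,dw,\ \ k\times E,\ \ \Omega Lg+i\sqrt n(E\cdot Rw)\sqrt M\Big),$$

$$H_1=k\cdot\Lambda w .$$

Let $\Pi_c$ be the orthogonal projection onto the vectors $(E,B,(J\cdot Rw)\sqrt M)$, which we identify with $(E,B,J)$. Let $Q=1-\Pi_c$, and let $\Pi_m$ project onto $Q\mathcal H\cap\ker(L-m)$. These projections do not depend on $(x,k)$, and

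$$H_0=H_c\oplus\bigoplus_{m\in\mathbb Z}m\Omega\,\Pi_m,\qquad\Pi_cH_1\Pi_c=0.\tag{4}$$

**Lemma 3.** *There is $U=(E,B,g)$, depending linearly on the data, with the following properties uniformly on bounded time intervals.*

1. *We have $g=0$ for $|w|>C\ell$, and $\|U(t)\|=\|W(0)\|+o(1)$.*
2. *We have $W=\Pi_cU+o(1)$ in $L^2_x$, and $\mathcal D=|QU|^2+o(1)$ in $L^1_x$.*
3. *With $P=H_0^w+\varepsilon H_1^w+hH_2-ih\partial_t$,*
$$\|\langle hD_x\rangle^{-1}\langle\varepsilon D_w\rangle^{-1}PU(t)\|=\tilde O(\varepsilon h).\tag{5}$$

*In (5), $\langle\varepsilon D_w\rangle$ is the identity on $(E,B)$, and*

$$H_2=-\tfrac12\Omega T|w|^2L+C_1(x)+\tfrac\varepsilon2(q\cdot D_w+D_w\cdot q).$$

*Here $q$ is a real polynomial in $w$ with smooth bounded coefficients. The operator $C_1$ is self-adjoint, of finite rank, smooth in $x$ and proportional to $T$. Its range lies in $\mathcal S$ and contains only the harmonics $L=0,\pm1$.*

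*Proof.* Let $f_\flat$ solve the Vlasov equation with the same $E$, but with source and datum multiplied by $1_{|p|\le\varepsilon\ell}$. The characteristic flow preserves volume and changes $|p|$ by $O(h)$. So $f_\flat$ is supported in $|w|\le C\ell$.

Duhamel's formula and the decay of $F_0$ give

$$\|\gamma^2(f-f_\flat)\|=O(h^\infty)(1+\sup_t\|E\|).$$

The same bound holds for $(f-f_\flat)/\sqrt{F_0}$ on $|p|\le h^{1/3}$, because there $T$ changes along characteristics only by a factor $1+o(1)$.

Define $g$ by $f_\flat\,dp=(nM_h/(hT))^{1/2}g\,dw$. Then

$$\int\frac{hT|f_\flat|^2}{F_0}dp=\int|g|^2dw,\qquad\int vf_\flat\,dp=\sqrt nR\int\frac w\gamma\sqrt{M_h}\,g\,dw .$$

The chain rule gives

$$ih\partial_tg=\gamma^{-1}(\Omega L+\varepsilon\Lambda w\cdot hD_x)g+\varepsilon h(q_h\cdot D_w+r_h)g+i\sqrt n\,\frac{E\cdot Rw}{\gamma}\sqrt{M_h}\,1_{|p|\le\varepsilon\ell}.$$

Here $q_h=\gamma^{-1}(\Lambda w\cdot\nabla_x\Lambda^{-1})\Lambda w+\Lambda^{-1}\tilde E$. The function $r_h$ comes from differentiating the weight and is bounded by a polynomial in $w$.

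On the support of $g$, the transport part is symmetric up to a multiplication operator of size $\tilde O(\varepsilon h)$. The coupling between $E$ and $g$ is symmetric up to $O(h^\infty)$. The energy estimate therefore proves part 1, and part 2 follows.

For part 3, expand $\gamma^{-1}$, $q_h$ and $\gamma^{-1}\sqrt{M_h}$ in $hT$. The first-order correction to the coupling is $hC_1$. The remainders have the forms $\tilde O(h^2)D_w$, $\tilde O(\varepsilon h)hD_x$ and $\tilde O(\varepsilon h)$, which gives (5). ∎

From now on, $U$ is multiplied by a time cutoff equal to $1$ near $[0,t_f]$. Symbols are supported where this cutoff is $1$, and norms are those of $L^2(\mathbb R^4;\mathcal H)$.

A *velocity cutoff* is a real $G\in C_c^\infty(\mathbb R^3_\eta)$ invariant under rotations about the third axis. It acts as $G(\varepsilon D_w)$ on $g$ and as $G(0)$ on $(E,B)$. It commutes with $L$, and

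$$[w_j,G]=i\varepsilon(\partial_jG)(\varepsilon D_w).$$

We call $G$ *flat* if it is constant near $0$. In that case $G-G(0)$ is $O(h^\infty)$ on $\mathcal S$, so $[H_0,G]=O(h^\infty)$.

**Lemma 4.** *Let $\tilde U=\chi^wGU$, with $\chi\in C_c^\infty(\mathbb R^8)$ and $G$ flat. Then $w^\alpha(\varepsilon D_w)^{\alpha'}\tilde U=\tilde O(1)$ for all multi-indices, and*

$$L\tilde U=O(1),\qquad(H_0^w-ih\partial_t)\tilde U=\tilde O(\varepsilon),\qquad P\tilde U=O(h).\tag{6}$$

*Also $[H_2,G']\tilde U=o(1)$ for every velocity cutoff $G'$.*

*Proof.* The first claim follows from the support of $g$. In the same way, $w^\alpha LGU=\tilde O(1/\varepsilon)$.

By (5), $\chi^wG(H_0^w-ih\partial_t)U=\tilde O(\varepsilon)$. Commuting $\chi^wG$ through the operator costs $O(h)(1+\|LGU\|)=\tilde O(\varepsilon)$. This proves the second estimate in (6). The first follows because $H_0-\omega-\Omega L$ is bounded on compact sets of $\zeta$.

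Next,

$$\|\langle w\rangle L\tilde U\|^2\le\|\langle w\rangle^2L\tilde U\|\,\|L\tilde U\|=\tilde O(1/\varepsilon).$$

Commuting $G'$ with $|w|^2$, $q$ or $C_1$ gains a factor $\varepsilon$. Hence $[H_2,G']\tilde U=\tilde O(\sqrt\varepsilon)$.

Finally,

$$P\tilde U=\chi^wGPU+[P,\chi^w]GU+\chi^w[P,G]U .$$

Apply the bounds just proved with larger cutoffs. The commutators $[H_0^w-ih\partial_t,\chi^w]$ and

$$\varepsilon[H_1^w,G]=ih(\Lambda^Tk)^w\cdot(\nabla G)(\varepsilon D_w)\tag{7}$$

contribute $O(h)$. All other terms are $o(h)$. ∎

For a smooth compactly supported symbol $\psi(\zeta)$ with values in $\mathcal S$, define the scalar *moment* $\tilde U_\psi=(\psi^*)^w\tilde U$. Letting the operators in $w$ act on $\psi$, we get

$$\tilde U_{(H_0-\omega)\psi}+\varepsilon\tilde U_{H_1\psi}=O(h).\tag{8}$$

The same identity holds for $U$. In particular, moments in directions where $H_0-\omega$ is invertible are $O(\varepsilon)$, with no logarithmic loss.

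## 3. Transport away from crossings

After extraction there are positive measures $\mu(d\zeta)$ and $\nu(d\zeta\,d\eta)$, the latter axisymmetric in $\eta$, such that

$$\langle a^w\Pi_cU,\Pi_cU\rangle\to\int a\,d\mu,\qquad\langle a^wGQU,QU\rangle\to\int aG\,d\nu .$$

By Lemma 3, for every time interval $I$,

$$\mu(t\in I)+\nu(t\in I)\le\mathcal E|I|.\tag{9}$$

By (4) and (6), $\mu$ is carried by

$$\mathcal C=\{\zeta:\det(H_c-\omega)=0\}.$$

Over $\mathcal M$, the matrix measure of $W$ is $ee^*\mu$. The measure $\nu$ is carried by the surfaces $\omega=m\Omega$, and on such a surface it is the measure of $\Pi_mU$. Set

$$X_\lambda=\partial_t+\{\lambda,\cdot\},\qquad X_m=\partial_t-m\nabla\Omega\cdot\nabla_k-\sqrt T\,k_\parallel\partial_{\eta_3}.$$

**Lemma 5 (waves).** *Consider a branch of $\mathcal M$ in a region where $\lambda\ne\pm\Omega,\pm2\Omega$, and where $X_\lambda\Omega\neq0$ whenever $\lambda=\pm3\Omega$. There $\mu$ is invariant under $X_\lambda$, and its trace at $t=0$ is $\mu_0$.*

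*Proof.* The vector $H_1e$ lies in $Q\mathcal H$ and contains only harmonics $|m|\le2$. So $e'=(\lambda-H_0)^{-1}H_1e$ is well defined. Put $\Pi=ee^*$ and $\Pi'=e'e^*+ee'^*$. Then $[H_0,\Pi']+[H_1,\Pi]=0$.

For a scalar test symbol $a$ it follows that

$$\tfrac ih\big[P,(a(\Pi+\varepsilon\Pi'))^w\big]=b^w+O(\varepsilon),$$

where

$$b=(\partial_ta)\Pi+\tfrac12\big(\{H_0,a\Pi\}-\{a\Pi,H_0\}\big)+ia[H_1,\Pi']+ia[H_2|_{\varepsilon=0},\Pi].$$

By (5), $\langle b^wU,U\rangle\to0$.

Take $a$ with small support near $\omega=\lambda$. By (8), the operator-valued measure of $U$ lives there on $\mathbb Ce\oplus\Pi_m\mathcal H$, for at most one $m$, with $|m|\ge3$. We compute the blocks of $b$.

Differentiating $H_0\Pi=\Pi H_0=\lambda\Pi$ gives $\Pi\{H_0,\Pi\}\Pi=\Pi\{\Pi,H_0\}\Pi$. Since $\langle H_1e',e\rangle$ is real, we obtain

$$e^*be=X_\lambda a,\qquad\Pi_mb\Pi_m=0,\qquad\Pi_mbe=ia\,\Pi_mH_1e'.$$

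The last block vanishes unless $|m|=3$. Thus $\int X_\lambda a\,d\mu=\int a\,d\mu'$, where $\mu'$ is a measure carried by $\{\lambda=\pm3\Omega\}$. Being an off-diagonal entry of a positive matrix measure, $\mu'$ is absolutely continuous with respect to $\mu$.

Let $s$ be a defining function of that hypersurface. Test with $\delta\varphi(s/\delta)a$, where $\varphi'(0)=1$, and let $\delta\to0$. Transversality shows that $\mu$ gives no mass to $\{s=0\}$. Hence $\mu'=0$.

For $a=a(x,k)$, the same computation at fixed time shows that $\langle(a\Pi)^wU(t),U(t)\rangle$ is uniformly Lipschitz in $t$, up to $O(\varepsilon)$. Its limit is the time slice of $\mu$ on the branch, because $(ih\partial_t-\lambda^w)(ae^*)^wU=O(\varepsilon)$. This identifies the trace at $t=0$. ∎

**Lemma 6 (particles).** *On $\{\omega=m\Omega\}$ with $|m|\in\{1,2\}$, the measure $\nu$ is invariant under $X_m$ outside $\mathcal C\times\{\eta=0\}$.*

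*Proof.* Take a real $a$ supported near $\omega=m\Omega$ and a velocity cutoff $G$. We may assume either that $G=0$ near $0$, or that $\operatorname{supp}a$ misses $\mathcal C$. The operator

$$\hat G=G(0)\Pi_c+QGQ$$

commutes exactly with $H_0$. Also $\hat G=G+\varepsilon\mathcal F_h$, where the finite-rank operators $\mathcal F_h$ converge, with Schwartz kernels, to

$$\mathcal F=-\partial_3G(0)\,(\Pi_cD_{w_3}+D_{w_3}\Pi_c).$$

Let $\tilde U$ be a localization whose cutoffs equal $1$ near $\operatorname{supp}a$ and near $\operatorname{supp}G\cup\{0\}$. By (5), $a^w\hat GP\tilde U=o(h)$. Hence

$$\tfrac ih\langle[P,a^w\hat G]\tilde U,\tilde U\rangle\to0 .$$

By (6), the part $(Q-\Pi_m)\tilde U$ is $\tilde O(\varepsilon)$, even after applying $L$. The part $\Pi_c\tilde U$ is annihilated up to $O(h^\infty)$ in the first case, and is $\tilde O(\varepsilon)$ in the second. So only $\Pi_m\tilde U$ contributes to the limit.

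The commutators with $H_2$ vanish in the limit by Lemma 4. In (7), the terms $\partial_1G$ and $\partial_2G$ shift $L$ by $\pm1$ and drop out. What remains is $\int X_m(aG)\,d\nu$, plus the contribution of $a\,\Pi_mi[H_1,\mathcal F]\Pi_m$.

For $|m|=2$ this last operator is zero. For $m=\pm1$, put

$$\phi_0=(w_1\mp iw_2)\sqrt{M/2},\qquad\phi_1=w_3\phi_0 .$$

Then $D_{w_3}\phi_0=\frac i2\phi_1$, and therefore

$$\Pi_mi[H_1,\mathcal F]\Pi_m=-\partial_3G(0)\sqrt T\,k_\parallel\,\phi_1\phi_1^* .$$

Let $\varsigma\ge0$ be the Wigner measure of $\langle g,\phi_1\rangle_{L^2_w}$, and put $\varsigma=0$ if $|m|=2$. We have shown

$$\int X_m(aG)\,d\nu=\partial_3G(0)\int a\sqrt T\,k_\parallel\,d\varsigma .\tag{10}$$

In the first case the right side is zero. In the second, apply (10) to $\delta G_0(\eta/\delta)$, where $\partial_3G_0(0)=1$, and let $\delta\to0$. This gives $k_\parallel(\nu|_{\eta=0}+\varsigma)=0$ off $\mathcal C$. Both measures are positive, so $k_\parallel\varsigma=0$ there. The right side of (10) again vanishes. ∎

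The $X_m$-trajectory that leaves a crossing from $\eta=0$ is

$$x=x_*,\qquad k=k(r),\qquad\eta_3=-\tfrac r2\sqrt T\,\big(k_{*\parallel}+k(r)_\parallel\big).$$

So an echo (3) is exactly a return of this trajectory to $\mathcal C\times\{\eta=0\}$.

## 4. The model equation in the layer

**Lemma 7.** *Let $A$ be self-adjoint on a Hilbert space, let $V$ lie in the domain of $A^2$, and let $\beta\in\mathbb R\setminus\{0\}$. Let $\mathcal U(\sigma',\sigma)$ be the propagator of*

$$i\xi'=K(\sigma)\xi,\qquad K(\sigma)=\begin{pmatrix}0&V^*\\V&\beta\sigma+A\end{pmatrix}.$$

*For every solution $\xi=(\alpha,\psi)$, the function $|\alpha(\sigma)|^2$ has limits at $\pm\infty$. With $\xi_0=(1,0)$,*

$$\lim_{\sigma\to-\infty,\ \sigma'\to+\infty}|\langle\mathcal U(\sigma',\sigma)\xi_0,\xi_0\rangle|^2=e^{-2\pi\|V\|^2/|\beta|}.$$

*Proof.* Normalize $\|\xi\|=1$ and put $c_j=\bar\alpha\langle\psi,A^jV\rangle$. Then $(|\alpha|^2)'=2\operatorname{Im}c_0$, and for $j=0,1$,

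$$ic_j'=\beta\sigma c_j+c_{j+1}+|\alpha|^2\langle V,A^jV\rangle-\langle V,\psi\rangle\langle\psi,A^jV\rangle .$$

For $j=0$ the last two terms are real. Hence

$$\beta\sigma\operatorname{Im}c_0=\operatorname{Re}c_0'-\operatorname{Im}c_1,\qquad\beta\sigma c_1=ic_1'+O(1).$$

Integration by parts shows that $|\alpha|^2$ converges at both ends, with error $O(1/|\sigma|)$. The constant depends only on $\beta$ and on $\|A^jV\|$ for $j\le2$.

Applying this in both arguments of $\mathcal U$ shows that the double limit exists. The convergence is uniform over the truncations $A1_{|A|\le N}$, whose propagators converge strongly on bounded intervals. We may therefore assume that $A$ is bounded.

In the upper half-plane define

$$\Theta(y)=\exp\Big(\frac i\beta\langle\log(y-A)V,V\rangle\Big).$$

This function is holomorphic and bounded. For large real $|y|$ it is a symbol of order $0$. Its modulus is $1$ for large positive $y$ and $e^{-\pi\|V\|^2/\beta}$ for large negative $y$.

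Let $\Gamma$ be the real line with a bounded detour above the spectrum of $A$. Differentiation and one integration by parts show that the oscillatory integral

$$\xi(\sigma)=\int_\Gamma e^{-i(y+\beta\sigma)^2/(2\beta)}\,\Theta(y)\,\big(1,(y-A)^{-1}V\big)\,dy$$

solves the equation. Split it smoothly into a bounded part and a part where $|y|$ is large. By stationary phase, the second part equals $c\,(\Theta(-\beta\sigma),0)+o(1)$ as $\sigma\to\pm\infty$, where $|c|^2=2\pi|\beta|$.

As $\sigma\to-\infty$, the bounded part tends to $0$. This follows from $|e^{-i\sigma y}|=e^{\sigma\operatorname{Im}y}$ and the Riemann–Lebesgue lemma. As $\sigma\to+\infty$, its first component also tends to $0$, because $\Theta$ is bounded and the detour can be moved onto the real axis.

Thus $\|\psi(\sigma)\|\to0$ at $-\infty$. For either sign of $\beta$, the ratio of the limits of $|\alpha|$ at $+\infty$ and $-\infty$ is $e^{-\pi\|V\|^2/|\beta|}$. ∎

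Below, $A$ is the Doppler shift. The limit does not depend on $A$, which is why one formula covers all angles.

## 5. Crossing the resonance

Let $\zeta_*$ satisfy $\omega=\lambda=m\Omega$, where $\lambda$ is simple, $|m|\in\{1,2\}$, and

$$\beta:=\{\lambda,m\Omega\}=m\,\dot x\cdot\nabla\Omega\neq0 .$$

Put $s=(m\Omega-\lambda)/\beta$. The key fact is that $s$ advances at the same rate along wave and particle trajectories:

$$\{\lambda,s\}=\{m\Omega,s\}=1\quad\text{on }\{s=0\}.\tag{11}$$

We work in a small neighbourhood $\mathcal O$ of $\zeta_*$. There both brackets exceed $1/2$, and $H_0-\omega$ is invertible on the orthogonal complement of $\mathbb Ce\oplus\Pi_m\mathcal H$.

By Lemmas 5 and 6, $\mu$ and $\nu$ are invariant on each side $\pm s>0$. They therefore have one-sided fluxes $\mu^\pm$ on $\Sigma=\{s=0,\ \omega=\lambda\}$ and $\nu^\pm$ on $\Sigma\times\mathbb R^3_\eta$. The sign $-$ denotes incoming flux.

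Define

$$V=\Pi_mH_1e,\qquad A=\Pi_mH_1\Pi_m=\sqrt T\,k_\parallel\,\Pi_mw_3\Pi_m .$$

With $\hat w=(w_1\mp iw_2)/\sqrt2$, where $\pm$ is the sign of $m$, we find

$$V=\sqrt T(k_\pm\mathsf J_\parallel+k_\parallel\mathsf J_\pm)\,w_3\hat w\sqrt M\quad(|m|=1),\qquad V=\sqrt T\,k_\pm\mathsf J_\pm\,\hat w^2\sqrt M\quad(|m|=2).$$

Since $\|w_3\hat w\sqrt M\|^2=1$ and $\|\hat w^2\sqrt M\|^2=2$, formula (2) reads $\tau=2\pi\|V\|^2/|\beta|$.

**Proposition 8.** *Near $\zeta_*$, the measures $\mu$ and $\nu$ give no mass to $\{s=0\}$. If $\nu^-$ vanishes near $(\zeta_*,\eta=0)$, then near $\zeta_*$,*

$$\mu^+=e^{-\tau}\mu^-,\qquad\nu^+|_{\eta=0}=(1-e^{-\tau})\mu^- .$$

*Proof.* The hypothesis on $\nu^-$ is used only in Step 5.

Take $\tilde U=\chi^wGU$, where $\chi\in C_c^\infty(\mathcal O)$ equals $1$ on a neighbourhood $\mathcal O'$ of $\zeta_*$, and $G$ is flat with $G(0)=1$. Extend all local symbols from a neighbourhood of $\operatorname{supp}\chi$. In particular, take $\lambda,s\in C_c^\infty(\mathbb R^6_{x,k})$ real. Set

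$$S=s^w,\qquad u=\tilde U_e,\qquad Z=(u,\Pi_m\tilde U).$$

By (6) and ellipticity,

$$\tilde U=e^wu+\Pi_m\tilde U+\tilde O(\varepsilon),\tag{12}$$

and the remainder is still $\tilde O(\varepsilon)$ after applying $L$.

The self-adjoint operator $S$ commutes with $\partial_t$ and with operators in $w$. Write $\mathrm{ad}\,Y=[Y,S]$. If $\Phi'$ is Schwartz, Fourier inversion and Taylor's formula give the standard expansion

$$[b^w,\Phi(S/r)]=\sum_{j=1}^N\frac{\Phi^{(j)}(S/r)}{j!\,r^j}\,\mathrm{ad}^j(b^w)+O\big((h/r)^{N+1}\big).\tag{13}$$

It is uniform under translations of $\Phi$. It applies to bounded symbols, and to the $(x,k)$-dependent coefficients of $P$.

**Step 1: the solution does not concentrate in the layer.** Take a real $\varphi\in C_c^\infty$ equal to $1$ on $[-1,1]$, and let $\Phi'=\varphi^2$. For $y\in\mathbb R$, write $\varphi_y=\varphi((S-y)/\varepsilon)$ and define $\Phi_y$ likewise. Since $P\tilde U=O(h)$,

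$$\tfrac ih\langle[P,\Phi_y]\tilde U,\tilde U\rangle=O(1).$$

By (13) and Lemma 4, the terms of $P$ contribute as follows:

- $hH_2$ contributes $\tilde O(\varepsilon)$;
- $\varepsilon H_1^w$ contributes $\tilde O(\|\varphi_y\tilde U\|+\varepsilon)$;
- $H_0^w$ contributes $\varepsilon^{-1}\langle\{H_0,s\}^w\varphi_y\tilde U,\varphi_y\tilde U\rangle+O(1)$.

By (4), the compression of $\{H_0,s\}$ to $\mathbb Ce\oplus\Pi_m\mathcal H$ is $\{\lambda,s\}\oplus\{m\Omega,s\}\ge1/2$. Also $\varphi_y$ commutes with quantized bounded symbols up to $O(\varepsilon)$. So (12) and Gårding's inequality give

$$\|\varphi_y\tilde U\|^2\le C\varepsilon+\tilde O(\varepsilon)\|\varphi_y\tilde U\| .$$

Hence $\|\varphi_y\tilde U\|^2\le C\varepsilon$, uniformly in $y$. Summing over translates, we obtain

$$\|1_I(S)\tilde U\|^2\le C|I|\quad\text{for every interval with }|I|\ge\varepsilon.\tag{14}$$

Since $G$ may equal $1$ on any ball, this proves the first assertion.

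Property (14) is preserved by quantized bounded symbols. It therefore holds for $Z$, for all moments, and by (12) for $L\tilde U$. Suppose $Y_1,Y_2$ satisfy (14), $r\ge\varepsilon$, and $\varphi=\Phi'\in C_c^\infty$. Then (13) yields

$$
\begin{aligned}
\langle\varphi(S/r)Y_1,Y_2\rangle&=O(r),\\
\langle[b^w,\varphi(S/r)]Y_1,Y_2\rangle&=O(h),\\
\tfrac ih\langle[b^w,\Phi(S/r)]Y_1,Y_2\rangle&=r^{-1}\langle\varphi(S/r)\{b,s\}^wY_1,Y_2\rangle+O(h/r).
\end{aligned}\tag{15}
$$

**Step 2: the layer measure and the total flux.** By (14), $\varepsilon^{-1/2}\varphi(S/\varepsilon)Z$ is bounded for each $\varphi\in C_c^\infty$. After extraction there is a positive measure $\rho$ on $\mathcal O'\times\mathbb R_\sigma$, with values in the trace-class operators on $\mathbb C\oplus\Pi_m\mathcal H$, such that

$$\varepsilon^{-1}\langle a^w\varphi(S/\varepsilon)\mathcal BZ,Z\rangle\to\int a\varphi\operatorname{tr}(\mathcal B\,d\rho)$$

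for compact $\mathcal B$. By (15), the order of the factors does not affect the limit.

Fix a real $a\in C_c^\infty(\mathcal O')$. The function $a^w\tilde U$ has all the properties of $\tilde U$ used above. Let $\varphi_1,\varphi_2\in C_c^\infty$ have integral $1$, with $\varphi_2$ supported in $\pm(1,2)$. Let $\Phi_1,\Phi_2$ be their primitives vanishing at $-\infty$, and put

$$\theta=\Phi_1(S/\varepsilon)-\Phi_2(S/\delta).$$

By (6) and (14),

$$\tfrac ih\langle[P,\theta]a^w\tilde U,a^w\tilde U\rangle=O(\sqrt\delta).$$

As in Step 1, the terms $H_1$ and $H_2$ contribute $\tilde O(\sqrt\varepsilon)$. Evaluate the $H_0$ term with (15), (12) and (11). Letting $h\to0$ and then $\delta\to0$ gives, for both signs,

$$\lim\varepsilon^{-1}\langle\varphi_1(S/\varepsilon)a^wZ,a^wZ\rangle=\int a^2d\mu^\pm+\int a^2G^2d\nu^\pm .\tag{16}$$

So the total flux

$$\mathfrak m=\mu^\pm+\int_\eta G^2d\nu^\pm$$

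is the same on both sides, and $\operatorname{tr}\rho\le\mathfrak m\otimes d\sigma$. We may write $d\rho=\rho(\zeta,\sigma)\,d\mathfrak m\,d\sigma$, with $\rho(\zeta,\sigma)\ge0$ of trace at most $1$.

**Step 3: the equation in the layer.** For a symbol $\psi$ with values in $\mathcal S\cap\Pi_m\mathcal H$, write $g_\psi=\tilde U_\psi$. In (8), the moments orthogonal to $\mathbb Ce\oplus\Pi_m\mathcal H$ are $O(\varepsilon)$. Therefore

$$
\begin{aligned}
(ih\partial_t-\lambda^w)u&=\varepsilon g_V+O(h),\\
(ih\partial_t-\lambda^w)g_\psi&=Sg_{\beta\psi}+\varepsilon g_{A\psi}+\varepsilon\langle V,\psi\rangle^wu+O(h).
\end{aligned}\tag{17}
$$

Let $\mathcal B=a(\zeta)\varphi(\sigma)\xi_1\xi_2^*$, where $\xi_1,\xi_2$ are fixed Schwartz vectors. Evaluate

$$\tfrac ih\big\langle[\lambda^w-ih\partial_t,\ a^w\varphi(S/\varepsilon)\xi_1\xi_2^*]Z,Z\big\rangle$$

once by (15) and once by (17). The errors in (17) contribute $O(\sqrt\varepsilon)$, by (14). In the limit,

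$$\int\operatorname{tr}\big((\partial_\sigma\mathcal B+i[K,\mathcal B])\,d\rho\big)=0,$$

where $K(\zeta,\sigma)$ is the operator of Lemma 7.

By density, the $\xi_j$ may depend smoothly on $(\zeta,\sigma)$. The operator $K$ is multiplication by $\beta\sigma+\sqrt Tk_\parallel w_3$ on the second component, plus a finite-rank operator with Schwartz kernel. So its propagator preserves Schwartz vectors and is smooth in the parameters. Choosing the $\xi_j$ to solve $i\xi'=K\xi$ gives

$$\rho(\zeta,\sigma')=\mathcal U(\sigma',\sigma)\,\rho(\zeta,\sigma)\,\mathcal U(\sigma',\sigma)^*\tag{18}$$

for $\mathfrak m$-almost every $\zeta$. By Lemma 7, $\langle\rho(\zeta,\sigma)\xi_0,\xi_0\rangle$ has limits $\rho^\pm(\zeta)$ as $\sigma\to\pm\infty$.

**Step 4: matching the wave flux.** We claim that

$$\mu^\pm=\rho^\pm\,\mathfrak m.\tag{19}$$

In this step, replace $\tilde U$ by $a^w\tilde U$. Let $\varphi=\Phi'$ have integral $1$ and support in $\pm(1,2)$. For large $N$, put

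$$\theta(s)=\Phi(s/(N\varepsilon))-\Phi(s/\delta),\qquad\theta_j=S^{-j}\theta(S).$$

The function $\theta$ is supported in $N\varepsilon\le|s|\le2\delta$. Thus $\theta_j$ is a dyadic sum of terms $r^{-j}\varphi_r(S/r)$, with $N\varepsilon\le r\le2\delta$ and with $\varphi_r$ bounded in $C_c^\infty$.

Pair the two equations (17) through $\theta_j$, and estimate $[\lambda^w,\theta_j]$ by (15). For $j=1,2$ this gives

$$
\langle\theta_{j-1}g_{\beta\psi},u\rangle=\varepsilon\Big(\langle\theta_jg_\psi,g_V\rangle-\langle\theta_jg_{A\psi},u\rangle-\big\langle\theta_j\langle V,\psi\rangle^wu,u\big\rangle\Big)+O\big(h(N\varepsilon)^{-j}\big).\tag{20}
$$

For $j=2$, each term in parentheses is $O(1/(N\varepsilon))$. Since $\beta\ne0$, it follows that $\langle\theta_1g_\psi,u\rangle=O(1/N)$ for every $\psi$.

Now take $j=1$ and $\psi=V/\beta$. The middle term in parentheses is $O(1/N)$. Up to $o(1)$, the other two have the form $\langle\theta_1b^wY,Y\rangle$ with $b$ real. They may be logarithmically large, but their imaginary parts are commutators, of size $O(h/(N\varepsilon))$ by (15). Hence

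$$\varepsilon^{-1}\operatorname{Im}\langle\theta_0g_V,u\rangle=O(1/N)+o(1).$$

The first equation of (17) and estimate (14) now give

$$\tfrac ih\langle[\lambda^w,\theta_0]u,u\rangle=O(1/N+\sqrt\delta)+o(1).$$

By (15), as $h\to0$ the left side tends to

$$\iint a^2\,\frac{\varphi(\sigma/N)}N\langle\rho\xi_0,\xi_0\rangle\,d\mathfrak m\,d\sigma-\int a^2\,\frac{\varphi(s/\delta)}\delta\{\lambda,s\}\,d\mu .$$

Letting $N\to\infty$ and $\delta\to0$ proves (19).

**Step 5: conclusion.** Shrink $\mathcal O$ and $\operatorname{supp}G$ so that $G^2\nu^-=0$. Then $\mathfrak m=\mu^-$, and (19) gives $\rho^-=1$.

Since $\rho\geq0$ has trace at most $1$, it follows that $\rho(\zeta,\sigma)\to\xi_0\xi_0^*$ in trace norm as $\sigma\to-\infty$. By (18) and Lemma 7, $\rho^+=e^{-\tau}$. Thus $\mu^+=e^{-\tau}\mu^-$.

Conservation of the total flux gives $\int_\eta G^2d\nu^+=(1-e^{-\tau})\mu^-$. Shrinking $\operatorname{supp}G$ to $\{0\}$ completes the proof. ∎

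## 6. Proof of Theorem 1

**Reduction to compact support.** Let $0\le a\le1$ be smooth and compactly supported in the regular set. Apply to the data the quantization of $\sum_\omega a(x,k,\omega)ee^*$. The new data have measure $a^2\mu_0$. The squared norm of the remainder tends to $\int(1-a)^2d\mu_0$, which can be made arbitrarily small.

By Lemma 3, all quantities in the theorem are, up to $o(1)$, bounded quadratic forms in $U$. We may therefore assume that $\mu_0$ has compact support in the regular set.

**The predicted measures.** Let $\mu^\sharp$ be obtained by transporting $\mu_0$ along the rays with weight $\mathcal A$. Let $\nu^\sharp$ be obtained by emitting, at each crossing, the mass $\mathcal A(t_j,z)(1-e^{-\tau_j})$ at $\eta=0$ and transporting it by $X_m$.

Together these measures have mass $\mathcal E$ per unit time. By (9), the inequalities $\mu\ge\mu^\sharp$ and $\nu\ge\nu^\sharp$ on a time interval therefore imply equality there.

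By compactness there is $t_0>0$ before which no ray from $\operatorname{supp}\mu_0$ has a crossing. Lemma 5 gives equality on $(0,t_0)$.

By compactness and transversality, there is also $0<\delta<t_0/2$ with the following property. The backward $X_m$-trajectory from any of these crossings stays off $\mathcal C$ for elapsed times in $(0,2\delta]$.

**Induction in time.** Suppose equality holds on $(0,t')$, where $t'\ge t_0$. Let $\zeta_*$ be a crossing of one of the rays, at a time $t_*<\min(t'+\delta,t_f)$.

Follow $X_m$ backward from $(\zeta_*,0)$ for time $2\delta$. The endpoint has time in $(0,t')$. It does not lie in $\operatorname{supp}\nu^\sharp$: otherwise a trajectory emitted earlier would reach $(\zeta_*,0)\in\mathcal C\times\{0\}$, which is an echo. By the induction hypothesis and Lemma 6, $\nu^-$ vanishes near $(\zeta_*,0)$.

Proposition 8 therefore applies at all these crossings. Together with Lemma 5, it gives $\mu\ge\mu^\sharp$ up to time $\min(t'+\delta,t_f)$.

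The emitted trajectories never return to $\mathcal C\times\{0\}$. In particular, those from distinct emission points are disjoint, and Lemma 6 applies along each of them. Hence $\nu\ge\nu^\sharp$ up to the same time. Equality follows, and finitely many steps reach $t_f$.

**Conclusion.** We have shown $(\mu,\nu)=(\mu^\sharp,\nu^\sharp)$, independently of the extracted subsequence. Since the matrix measure of $W$ is $ee^*\mu$, this proves the first statement.

Equality holds in (9), so no mass escapes to infinity in $x$, $k$, $\omega$ or $\eta$. Thus $|\Pi_cU|^2$ and $|QU|^2$ converge to the $(t,x)$-marginals of $\mu^\sharp$ and $\nu^\sharp$. The field $X_m$ does not move $x$, so Lemma 3 gives the stated limits of $|W|^2$ and $\mathcal D$. ∎

## 7. Proof of Theorem 2

**Geometry.** The system is invariant under translations in $x_2$ and $x_3$. Applying Lemma 3 to derivatives of the solution gives $D_{x_2}U,\,D_{x_3}U=O(1)$. So all measures are carried by $k_2=k_3=0$.

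On this set, the nonzero eigenvalues of $H_c$ solve one of the equations

$$\omega^2=n+k_1^2,\qquad(\omega^2-k_1^2)(\omega^2-n-\Omega^2)=n(\omega^2-n).$$

These have no common solution, so the first (ordinary) branch is simple. Its rays are straight lines of speed $\kappa/\omega$, and $|\mathsf J_\parallel|^2=n/(2\omega^2)$. Formula (2) gives the stated value of $\tau$.

The rays have a single crossing, at $x_1=0$, with $m=1$. Along the emitted trajectories, $k_1$ decreases from $\kappa$ to $-\kappa$ in time $r_0=2\kappa/\Omega'(0)$, at which point an echo occurs. In between they avoid $\mathcal C$, since at $\omega=\Omega$ the second branch has $k_1^2=2\omega^2-n>\kappa^2$.

By the assumption on the width, the whole packet crosses before the first echo. Section 6 and Lemma 6 then show that the tube swept out by these trajectories carries total $\nu$-flux $(1-e^{-\tau})\|\Psi\|^2$.

**The coherent part of the particle response.** Let $\phi_1$ and $\varsigma$ be as in Lemma 6, with $m=1$, and put

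$$\Pi_\sharp=\Pi_c+\phi_1\phi_1^* .$$

This projection commutes with $H_0$. Also $V$ is a multiple of $\phi_1$.

The term in $\varepsilon H_1^w$ containing $k_3$ contributes only $O(\varepsilon h)$ to the equation for $\Pi_\sharp U$. For $j=1,2$, the range of $(1-\Pi_\sharp)w_j\Pi_\sharp$ lies in $Q\mathcal H$ and has no component with $L=1$. Near $\omega=\Omega$, identity (8) therefore expresses the corresponding moments as $\varepsilon\sqrt T$ times bounded moments, up to $O(h)$. Finally, $q=0$ here, so $H_2$ is proportional to $T$.

Microlocally near the closed tube, we conclude that

$$\big(H_0^w+\varepsilon\Pi_\sharp H_1^w\Pi_\sharp-ih\partial_t\big)\Pi_\sharp U=hT\,b^wU+o(h),\tag{21}$$

where $b$ is a smooth finite-rank symbol independent of $T$. Commuting (21) with scalar symbols $a$ supported off $\mathcal C$ gives

$$\Big|\int X_1a\,d\varsigma\Big|\le CT\int|a|\,d\nu .\tag{22}$$

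The constant is uniform up to the ends of the tube. In particular, $\varsigma$ has one-sided fluxes $\varsigma^\pm$ at both ends.

The right side of (21) is $O(h)$, and $\Pi_\sharp\tilde U$ satisfies (14). So Step 2 of Proposition 8 applies to $\Pi_\sharp\tilde U$, with the operator in (21) in place of $P$. At each end it gives

$$\mu^++\varsigma^+=\mu^-+\varsigma^-=\operatorname{tr}(\rho_\sharp)\,\mathfrak m,\tag{23}$$

where $\rho_\sharp$ is the compression of $\rho$ to the span of $\xi_0$ and $(0,\phi_1)$.

At the first end, $\varsigma^-=0$ and $\mu^+=e^{-\tau}\mu^-$. By (23), $\varsigma^+=(1-e^{-\tau})\mu^-$. Integrating (22) along the tube shows that the total flux $\varsigma^-$ at the second end is at least

$$(1-CTr_0)(1-e^{-\tau})\|\Psi\|^2 .$$

**Re-emission.** At the second end, $\mu^-=0$. Indeed, the incoming rays have $k_1$ near $-\kappa$, and Lemma 5 traces them back to $t=0$, where they carry no mass. By (19), $\rho^-=0$.

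Since $k_\parallel=0$, we have $A=0$. The span of $\xi_0$ and $(0,\phi_1)$ is then invariant under $K$. On this two-dimensional space, Lemma 7 and unitarity show that the transition probability from the second state to the first is $1-e^{-\tau}$. By (18), (19) and (23),

$$\mu^+=(1-e^{-\tau})\,\varsigma^- .$$

The reflected rays travel into $x_1<0$ and meet no further resonance. Lemma 5 transports this flux without loss, which proves the theorem. ∎
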